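\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Equilibrium dynamics of infinite Coulomb systems]{Newtonian dynamics of infinite Coulomb systems in thermal equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the time evolution of infinitely extended classical Coulomb systems in equilibrium, in every dimension $d\geq 2$ and at every positive temperature. The models are jellium and the two-component plasma. A first argument gives global solutions of Newton's equations which preserve any thermodynamic limit of the periodic Gibbs measures. It covers jellium with point charges. A second argument gives uniqueness, a measure preserving flow and convergence of the finite volume dynamics. It applies to smeared charges for all $d\geq 2$ and to point charges for $d\geq 4$. The method adapts one introduced by Bourgain and Bulut for the nonlinear wave equation.
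\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with Newton's equations for infinitely many charges distributed over $\R^d$ according to a Gibbs measure. For short range forces, the corresponding evolution was constructed by Lanford \cite{L}, by Marchioro, Pellegrinotti and Presutti \cite{MPP}, and by Presutti, Pulvirenti and Tirozzi \cite{PPT}; see \cite{FD,CMP} for initial data out of equilibrium. These works rely on the absolute summability of the forces, which fails for the Coulomb interaction. One-dimensional Coulomb systems were treated by Marchioro and Pulvirenti \cite{MP}, and overdamped Coulomb diffusions by Osada \cite{O} and by Osada and Osada \cite{OO}. For $d\geq 2$ we know of no construction of the Newtonian dynamics, although its time correlation functions are basic objects in the theory of charged fluids \cite{M}.

We obtain such a construction by following the strategy of Bourgain and Bulut \cite[Section 4]{BB}. In the first part of the paper, invariance of the finite volume Gibbs measures yields space-time bounds and global solutions. In the second part, these bounds are inserted into an estimate for the difference of two solutions.

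\subsection{The initial value problem}

Fix $d\geq 2$ and an inverse temperature $\beta>0$. Write $B_r=\{|x|<r\}$, and let $g$ be the Coulomb kernel, $-\Delta g=\delta_0$. The shape of a charge is a measure $\eta$, which is either $\delta_0$ ({\it point charges}) or a smooth radial probability density supported in $B_{1/2}$ ({\it smeared charges}). The radius $1/2$ only fixes the unit of length. The pair potential is
\[
V=g*\eta*\eta,
\]
so that $V=g$ outside $B_1$. For particles of unit mass and charges $e_i=\pm1$, the equations of motion are formally $\ddot x_i=-\sum_{j\neq i}e_ie_j\nabla V(x_i-x_j)$.

We sum this series over large balls centered at $x_i$, with a smooth cutoff. Let $\chi$ be a smooth radial probability density supported in $\{1<|x|<2\}$, and put
\[
\chi_R=R^{-d}\chi(\cdot/R),\qquad W_R=V-V*\chi_R.
\]
The letters $R$ and $r$ will always denote elements of $\{2,4,8,\dots\}$. By Newton's theorem, $W_R$ is nonnegative and vanishes outside $B_{2R+1}$, and $\nabla W_R=\nabla V$ on $B_{R-1}$. Define
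\[
F_i^R=-\sum_{j\neq i}e_ie_j\nabla W_R(x_i-x_j).
\]
A uniform background charge would not contribute to $F_i^R$, by symmetry.

A {\it configuration} is an unordered family $X=(x_i,v_i,e_i)_i$ with finitely many $x_i$ in each ball. A {\it motion} $\Gamma$ is an unordered family of charged $C^1$ paths $x_i:\R\to\R^d$, of which only finitely many meet a given ball in a given bounded time interval. Its configuration at time $t$, with $v_i=\dot x_i$, is denoted by $\Gamma(t)$. We call $\Gamma$ a {\it solution} if
\begin{align}
v_i(t)=v_i(0)+\lim_{R\to\infty}\int_0^tF_i^R(\Gamma(s))\,ds\quad\text{for all } i \text{ and } t,\label{newton}
\end{align}
and if, in the case of point charges, no two particles ever collide.

As with short range forces, uniqueness requires a growth condition at infinity. Set
\begin{align*}
m_R(X)&=1+\max_{|x_i|<R}\Big(|v_i|+\sum_{j\neq i}W_2(x_i-x_j)\Big),\\
b_R(X)&=\sup_{|x|<R}\Big|\sum_je_j\nabla(W_{2R}-W_R)(x-x_j)\Big|,
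\end{align*}
with $\max\emptyset=0$. The first quantity controls velocities and crowding. The second is the field produced by the charges at distance about $R$. A motion is {\it tempered} if for every $T$ there is $C_T<\infty$ such that
\begin{align}
\lVert m_R\rVert_{L_t^4(-T,T)}\leq C_T\log R,\qquad \lVert b_R\rVert_{L^1_t(-T,T)}\leq C_TR^{-1/2}\qquad\text{for all }R.\label{tempered}
\end{align}

Our truncated problems are posed on the torus $\T_L=\R^d/L\mathbb{Z}^d$. Let $g_L$ be the mean zero solution of $-\Delta g_L=\delta_0-L^{-d}$ on $\T_L$, let $V_L=g_L*\eta*\eta$, and consider the Hamiltonian
\begin{align}
H=\frac12\sum_{i=1}^N|v_i|^2+U,\qquad U=\sum_{i<j}e_ie_jV_L(x_i-x_j).\label{ham}
\end{align}
We treat two {\it Gibbs measures}. In both, the velocities are Gaussian with variance $\beta^{-1}$ in each component, and are independent of each other and of the positions.

\medskip
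\noindent (A) {\it Jellium}, with point or smeared charges. Fix a density $\varrho>0$ and take $L\in\varrho^{-1/d}\mathbb{N}$, $N=\varrho L^d$ and $e_i=1$. The positions have density proportional to $e^{-\beta U}$.

\medskip
\noindent (B) {\it The two-component plasma}, with smeared charges. Fix an activity $z>0$. The number, charges and positions of the particles have weight
\[
\frac{z^N}{N!}\,\mathbf{1}_{\{\sum e_i=0\}}\exp\Big(-\frac\beta2\sum_{i,j}e_ie_jV_L(x_i-x_j)\Big)\,dx_1\cdots dx_N .
\]
For $d\geq 3$ this model is not normalizable with point charges, so some regularization is part of its definition.

\medskip
The flow of \eqref{ham} is almost surely global by conservation of energy, and it preserves the Gibbs measure by Liouville's theorem. Extending periodically, we get a translation invariant measure $\mu_L$ on configurations in $\R^d$ and a random motion $\Gamma_L$ such that $\Gamma_L(t)$ has law $\mu_L$ for all $t$.

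A {\it thermodynamic limit} is a weak limit $\mu$ of measures $\mu_{L_k}$ with $L_k\to\infty$; the topologies are specified in Section 2.1. Such limits exist by Lemma \ref{lem-local}. We assume neither uniqueness of $\mu$ nor decay of correlations.

\subsection{Discussion of the main results}

Both theorems below hold in models (A) and (B), for all values of $\beta$, $\varrho$ and $z$.

\vspace{0.15in}
\noindent{\bf 1.2.1. Compactness based argument.} The first result gives global existence and invariance.

\begin{theorem}\label{thm1}
Let $d\geq2$, and let $\mu=\lim\mu_{L_k}$ be a thermodynamic limit. Then the sequence $(\Gamma_{L_k})$ is tight. Each of its limits in law $\Gamma$ is almost surely a tempered solution of \eqref{newton}, and $\Gamma(t)$ has law $\mu$ for every $t\in\R$. In particular, $\mu$-almost every configuration is the initial datum of a global tempered solution.
\end{theorem}

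The proof uses two static estimates, both uniform in $L$: an exponential moment for $m_R$, and the bound $O(R^{-1})$ for the expected field of the charges beyond distance $R$. Invariance turns them into space-time estimates for the nonlinear evolution, as in \cite[Lemma 4.1]{BB}. For particle systems this use of invariance goes back to \cite{L}.

The static estimates rest on known tools. For jellium we use isotropic averaging, as in Thoma \cite{T}, and the stress tensor form of the loop equation, as in Lebl\'e and Serfaty \cite{LS}. For the two-component plasma we use the sine-Gordon transformation, as in Fr\"ohlich and Park \cite{FP}. We prove the versions that we need.

\vspace{0.15in}
\noindent{\bf 1.2.2. Stability based argument.} The second result shows that the evolution is deterministic.

\begin{theorem}\label{thm2}
Assume that the charges are smeared and $d\geq2$, or that they are points and $d\geq4$. Then every configuration is the initial datum of at most one tempered solution. The set $\Sigma$ of configurations that have one is Borel, and these solutions define a measurable flow $(\Phi_t)_{t\in\R}$ on $\Sigma$.

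If $\mu=\lim\mu_{L_k}$ is a thermodynamic limit, then $\mu(\Sigma)=1$ and $\mu$ is invariant under $\Phi_t$. The whole sequence $(\Gamma_{L_k})$ converges in law to the tempered solution with initial law $\mu$. In particular, for bounded continuous $f_1,\dots,f_n$ and all times $t_1,\dots,t_n$,
\begin{align}
\lim_{k\to\infty}\E\prod_{l=1}^nf_l(\Gamma_{L_k}(t_l))=\int\prod_{l=1}^nf_l(\Phi_{t_l}X)\,d\mu(X).\label{corr}
\end{align}
If the initial data $\Gamma_{L_k}(0)$ are realized on one probability space and converge in probability, then so do the motions.
\end{theorem}

Because of the Coulomb tail, discarding the charges beyond distance $R$ produces an error which is only a negative power of $R$. The Gronwall factor must therefore be a smaller power of $R$. This is the situation of \cite[Section 4]{BB}, where it is resolved by the logarithmic size of the bounds coming from invariance.

Here the Lipschitz constant of the truncated force is of order $(\log R)^2$, which is one logarithm too many. Since the equation is of second order, weighting the positions by $\log R$ reduces the growth rate to $\log R$. Weights of this type were used for the Vlasov--Poisson system in \cite{LP,I}. The estimate is then iterated over spatial scales, in the spirit of \cite{L} and of the infinite volume results for the Schr\"odinger equation in \cite{B,BS}.

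We stress that for point charges in dimensions $2$ and $3$ we prove Theorem \ref{thm1} only. Our bounds do not control the amplification caused by close encounters in those cases, and uniqueness remains open.

\section{Preliminaries and equilibrium estimates}

Constants $c,C>0$ may depend on $d,\beta,\varrho,z,\eta,\chi$, but not on $L$ or $R$. We write $n(B)$ for the number of particles in $B$, and $\E_L$ for expectation under $\mu_L$.

\subsection{Spaces of configurations and paths}

Let $\mathbb{X}$ be the space of configurations, regarded as counting measures. Its topology is generated by the sums $\sum_if(x_i,v_i,e_i)$, where $f$ is bounded, continuous and zero for large $|x|$. Let $\mathbb{M}$ be the analogous space of families of charged paths in $C^1(\R;\R^d)$, with $x(0)$ in the role of $x$. Paths converge if they converge in $C^1$ on compact intervals.

We use the following standard facts \cite[Chapter 4]{K}. Both spaces are Polish. Along a convergent sequence, the particles starting in a ball can eventually be matched with those of the limit so that each of them converges, provided that no particle of the limit starts on the boundary. A sequence of random elements is tight if, for each ball, the number of particles starting in it is tight, and all these particles lie in a fixed compact set with probability arbitrarily close to one.

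\subsection{A deterministic estimate on the force}

Let $k(x)=|x|^{-d}$ for point charges, and $k(x)=\langle x\rangle^{-d}$ for smeared charges. Since $g*\chi_2$ is constant on $\overline{B_2}$ and strictly smaller than $g$ there, we have
\begin{align}
W_2\geq c\ \text{ on }\overline{B_1},\qquad W_2(x)\geq c|x|^{2-d}\ \text{ on }\overline{B_1}\text{ for point charges.}\label{lower}
\end{align}

\begin{lemma}\label{lem-det}
For all $R$ and $x,y\neq0$,
\begin{align}
|\nabla W_R(x)-\nabla W_R(y)|\leq C\big(k(x)+k(y)\big)|x-y|.\label{lip}
\end{align}
Under the hypothesis of Theorem \ref{thm2}, every configuration satisfies
\begin{align}
\max_{|x_i|<R}\ \sum_{j\neq i,\ |x_j|<R}k(x_i-x_j)\leq C\big(m_R^2+m_R\log R\big).\label{ksum}
\end{align}
\end{lemma}

\begin{proof}
Write $k=s^{-d}$, so that $s(x)$ is $|x|$ or $\langle x\rangle$. By scaling, $|\partial^\alpha(V*\chi_R)(x)|\leq C(R+|x|)^{2-d-|\alpha|}$ for $|\alpha|=1,2$. Hence $|\nabla W_R|\leq Cs^{1-d}$ and $|\nabla^2W_R|\leq Cs^{-d}$. Let $s_0=\min(s(x),s(y))$. If $|x-y|\leq s_0/2$, then \eqref{lip} follows from the mean value theorem. Otherwise its left side is at most $Cs_0^{1-d}\leq 2Cs_0^{-d}|x-y|$.

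By \eqref{lower} we have $k\leq CW_2^2$ on $\overline{B_1}$. For point charges this uses $d\leq2(d-2)$, and it is the only place where $d\geq4$ is needed. So the terms of \eqref{ksum} with $|x_i-x_j|\leq1$ contribute at most $Cm_R^2$. Again by \eqref{lower}, a subset of $B_R$ of diameter at most one contains at most $Cm_R$ particles. Summing over small cubes bounds the other terms by $Cm_R\log R$.
\end{proof}

\subsection{Local estimates}

Comparing Laplacians and means gives
\begin{align}
V_L-V_L*\chi_R=\sum_{p\in\mathbb{Z}^d}W_R(\cdot-Lp)-L^{-d}\int W_R.\label{per}
\end{align}

\begin{lemma}\label{lem-local}
For $L\geq20$ and all $R$,
\begin{align}
\E_L\,e^{c\,n(B_1)}\leq C,\qquad \E_L\,e^{c\,m_R}\leq CR^d.\label{local}
\end{align}
In model (A), for every $f\geq0$ supported in $\overline{B_1}$,
\begin{align}
\E_L\sum_{i\neq j,\ |x_j|<1}f(x_i-x_j)\leq C\lVert f\rVert_{L^1}.\label{pair}
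\end{align}
\end{lemma}

\begin{proof}
Put $h_i=\sum_{j\neq i}W_2(x_i-x_j)$. We claim that
\begin{align}
\E_L\sum_{|x_i|<1}e^{\beta h_i}\leq C.\label{palm}
\end{align}
This implies \eqref{local}. Indeed, if a ball of diameter one contains $n$ particles, then each of them has $h_i\geq c(n-1)$, which gives the first bound after a covering and H\"older's inequality. For the second, bound $e^{cm_R}$ by $e^c(1+\sum_{|x_i|<R}e^{c|v_i|+ch_i})$ and use translation invariance and the independence of the velocities.

{\it Model} (A). Let $U_{i,y}$ be the value of $U$ after $x_i$ is replaced by $x_i+y$. By \eqref{per},
\[
\int\chi_2(y)U_{i,y}\,dy=U-h_i+(N-1)L^{-d}\int W_2\leq U-h_i+C.
\]
Jensen's inequality therefore gives
\begin{align}
e^{\beta h_i}e^{-\beta U}\leq C\int\chi_2(y)e^{-\beta U_{i,y}}\,dy.\label{iso}
\end{align}
Multiply by $\mathbf 1_{B_1}(x_i)$, integrate over all positions and sum over $i$. After the change of variable $x_i\mapsto x_i-y$, the left side of \eqref{palm} is bounded by $C\,\E_L\sum_i(\mathbf 1_{B_1}*\chi_2)(x_i)=C\varrho|B_1|$.

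If we multiply \eqref{iso} instead by $\mathbf 1_{B_1}(x_j)f(x_i-x_j)$ and use $h_i\geq0$, we bound the left side of \eqref{pair} by
\[
C\,\E_L\sum_{i\neq j,\ |x_j|<1}(f*\chi_2)(x_i-x_j)\leq C\lVert f\rVert_{L^1}\E_L\,n(B_6)^2\leq C\lVert f\rVert_{L^1}.
\]

{\it Model} (B). The function $V_L$ is smooth and of positive type. Let $\varphi$ be the centered Gaussian field on $\T_L$ with covariance $\beta V_L$, and let $\theta$ be independent and uniform in $[0,2\pi]$. The expectation of $\prod_j\exp(\mathrm{i}e_j(\varphi(x_j)+\theta))$ is
\[
\mathbf 1_{\{\sum e_j=0\}}\exp\Big(-\frac\beta2\sum_{i,j}e_ie_jV_L(x_i-x_j)\Big).
\]
Let $\langle\cdot\rangle$ denote expectation under the law of $(\varphi,\theta)$ reweighted by the positive factor $\exp(2z\int\cos(\varphi+\theta))$ and normalized. Summing over $N$ and over the charges, we find for bounded $f$ on $\T_L$
\[
\E_L\prod_{j=1}^N(1+f(x_j))=\Big\langle\exp\Big(2z\int f\cos(\varphi+\theta)\Big)\Big\rangle\leq e^{2z\lVert f\rVert_{L^1}}.
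\]
Thus every exponential moment of $n(B_6)$ is bounded uniformly in $L$. Since $W_2$ is bounded, $h_i\leq Cn(B_6)$ for $|x_i|<1$, and \eqref{palm} follows.
\end{proof}

In particular the family $(\mu_L)$ is tight.

\subsection{The far field}

By \eqref{per}, the force $F_i=-\nabla_{x_i}U$ of the periodic system splits as
\begin{align}
F_i=F_i^R+e_i\cE_R(x_i),\qquad \cE_R(x)=-\sum_{j=1}^Ne_j\nabla(V_L*\chi_R)(x-x_j).\label{split}
\end{align}
Here $F_i^R$ is computed in the periodic extension. The term $j=i$ of $\cE_R(x_i)$ vanishes because $V_L*\chi_R$ is smooth and even.

\begin{lemma}\label{lem-far}
For $L\geq200R$,
\begin{align}
\E_L\sup_{B_R}|\cE_R|\leq CR^{-1},\qquad \E_L\,b_R\leq CR^{-1}.\label{far}
\end{align}
\end{lemma}

\begin{proof}
We have $b_R=\sup_{B_R}|\cE_R-\cE_{2R}|$, so it suffices to prove the first bound for $L\geq100R$. By translation invariance and the embedding $W^{d,1}(B_1)\subset L^\infty(B_1)$, rescaled to $B_R$, this reduces to
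\begin{align}
\E_L|\partial^\alpha\cE_R(0)|\leq CR^{-1-|\alpha|},\qquad|\alpha|\leq d.\label{far0}
\end{align}

{\it Model} (B). For smooth real $h$ on $\T_L$ put $Q=\sum_je_j(V_L*h)(x_j)$ and $q=\int h\,(V_L*h)$. The computation in the previous proof gives, for $s\in\R$,
\[
\big\langle e^{\mathrm{i}s\int\varphi h}\big\rangle=e^{-\beta s^2q/2}\,\E_L\,e^{-\beta sQ}.
\]
The left side has modulus at most one, so $\E_L\cosh(\beta sQ)\leq e^{\beta s^2q/2}$. Letting $s\to0$ yields $\beta\,\E_LQ^2\leq q$. For $h=\partial_l\partial^\alpha\chi_R$, the variable $Q$ is, up to sign, a component of $\partial^\alpha\cE_R(0)$, and
\[
q\leq\lVert\partial^\alpha\chi_R\rVert_{L^2}^2\leq CR^{-d-2|\alpha|}.
\]
This proves \eqref{far0}, since $d\geq2$.

{\it Model} (A). Let $\zeta=\eta*\chi$, and define the smooth fields
\[
\rho=\sum_{j=1}^N\zeta(\cdot-x_j),\qquad E=-\nabla g_L*\rho
\]
on $\T_L$. Then $E$ is a gradient and $\dv E=\rho-\varrho$. The function $W=V-V*\chi*\chi$ is nonnegative, integrable and supported in $\overline{B_5}$, and $|x||\nabla W(x)|\leq C|x|^{2-d}$. Identify it with its periodization. Up to an additive constant, $U$ equals
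\[
\widetilde U=\frac12\int_{\T_L}|E|^2+\sum_{i<j}W(x_i-x_j),
\]
and $F_i=(\zeta*E)(x_i)-\sum_{j\neq i}\nabla W(x_i-x_j)$.

We first show that
\begin{align}
\E_L|E(0)|^2\leq C.\label{energy}
\end{align}
Divide $\T_L$ into $N$ cubes $K_j$ of volume $\varrho^{-1}$, and let $\pi$ be the law under which the $x_j$ are independent and uniform in $K_j$. Then $E$ is the sum of the independent centered fields $-\nabla g_L*\zeta*(\delta_{x_j}-\varrho\mathbf 1_{K_j})$. Each has $L^2$ norm at most $C$ by Poincar\'e's inequality, because its source is bounded, has integral zero and has support of bounded diameter. Also $\E_\pi\sum_{i\neq j}W(x_i-x_j)\leq N\varrho\lVert W\rVert_{L^1}$. Hence $\E_\pi\widetilde U\leq CN$.

Let $Z$ be the average of $e^{-\beta\widetilde U}$ over $\T_L^N$. Restricting to configurations with one particle in each cube, we get
\[
Z\geq\frac{N!}{N^N}\,\E_\pi e^{-\beta\widetilde U}\geq e^{-CN}.
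\]
Since relative entropy is nonnegative, $\beta\,\E_L\widetilde U\leq-\log Z\leq CN$. This gives \eqref{energy} by translation invariance.

Next let $f$ be a smooth vector field supported in $B_{2R}$ with $|f|+R|\nabla f|\leq CR^{-d}$, and put $Y=\int f\cdot E$. We claim that
\begin{align}
\E_L|Y|\leq CR^{-1}.\label{Y}
\end{align}
Since $E$ is a gradient,
\[
\rho E=\varrho E+\dv\big(E\otimes E-\tfrac12|E|^2I\big).
\]
Moreover $\sum_if(x_i)\cdot(\zeta*E)(x_i)$ differs from $\int\rho\,f\cdot E$ by at most $CR^{-d-1}\int_{B_{5R}}\rho|E|$. Symmetrizing the terms that contain $\nabla W$, we obtain
\begin{align*}
\Big|\sum_if(x_i)\cdot F_i-\varrho Y\Big|\leq CR^{-d-1}\bigg(&\int_{B_{5R}}(|E|^2+\rho^2)\\
&+\sum_{i\neq j,\ |x_j|<5R}|x_i-x_j||\nabla W(x_i-x_j)|\bigg).
\end{align*}
By \eqref{energy} and Lemma \ref{lem-local}, the right side has expectation at most $CR^{-1}$.

Now let $\psi(y)=y(y^2+R^{-2})^{-1/2}$, so that $|\psi|\leq1$, $|\psi'|\leq R$ and $y\psi(y)\geq|y|-R^{-1}$. The density $e^{-\beta U}$ belongs to $W^{1,1}$, since $U$ does and is bounded below. Integration by parts gives
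\begin{align}
\beta\,\E_L\Big[\psi(Y)\sum_if(x_i)\cdot F_i\Big]=-\E_L\sum_i\Big[\psi(Y)\dv f(x_i)+\psi'(Y)f(x_i)\cdot\nabla_{x_i}Y\Big].\label{ibp}
\end{align}
Here $\nabla_{x_i}Y=(\nabla g_L*\zeta*\dv f)(x_i)$. This is $O(R^{-d})$ for $x_i\in B_{2R}$, because $|\nabla g_L(x)|\leq C|x|^{1-d}$ for $|x|\leq L/2$. So \eqref{ibp} is $O(R^{-1}+R^{1-d})=O(R^{-1})$. It follows that $\E_LY\psi(Y)\leq CR^{-1}$, which proves \eqref{Y}.

Taking $f$ to be $R^{|\alpha|}\partial^\alpha\chi_R$ times a unit vector, we get \eqref{far0} with $\chi_R*E$ in place of $\cE_R$. Finally,
\[
\cE_R-\chi_R*E=-\sum_j\nabla(\chi_R*u)(\cdot-x_j),\qquad u=g*(\eta*\eta-\zeta),
\]
where the sum runs over the periodic extension. By Newton's theorem $u$ is integrable and compactly supported. The derivative of order $\alpha$ of this difference at the origin is therefore at most $CR^{-d-1-|\alpha|}n(B_{5R})$, and \eqref{far0} follows.
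\end{proof}

The functions $m_R$ and $b_R$ are lower semicontinuous on $\mathbb{X}$, and so is the sum in \eqref{pair} when $f$ is. Consequently every thermodynamic limit $\mu$ satisfies \eqref{local} and the bound on $b_R$ in \eqref{far} for all $R$. In model (A) it also satisfies \eqref{pair} for lower semicontinuous $f$.

\section{Proof of Theorem \ref{thm1}: compactness based approach}

\subsection{Space-time estimates}

The next lemma transfers the static bounds to the evolution. It uses only the law of the configuration at each fixed time.

\begin{lemma}\label{lem-st}
Let $\Gamma$ be a random motion. Assume either that $\Gamma(t)$ has law $\mu_L$ for all $t$, with $L\geq200R$, or that $\Gamma(t)$ has law at most $A\mu$ for all $t$, where $A$ is a constant and $\mu$ is a thermodynamic limit. Then
\begin{align}
\PP\big(\lVert m_R\rVert_{L_t^4(-T,T)}>C_T\log R\big)+\PP\big(\lVert b_R\rVert_{L^1_t(-T,T)}>R^{-1/2}\big)\leq C_TR^{-1/2},\label{st}
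\end{align}
where $C_T$ may also depend on $A$. In the second case $\Gamma$ is almost surely tempered.
\end{lemma}

\begin{proof}
By \eqref{local}, $\E\,m_R(\Gamma(t))^q\leq CR^d(Cq)^q$ for all $t$ and $q\geq4$. Minkowski's inequality gives
\[
\big(\E\lVert m_R\rVert_{L_t^4(-T,T)}^q\big)^{1/q}\leq CT^{1/4}R^{d/q}q.
\]
Choose $q=4+\log R$ and apply Markov's inequality at $e$ times the right side. This bounds the first probability in \eqref{st} by $R^{-1}$. The second is bounded using \eqref{far} and Fubini's theorem. The last assertion follows from the Borel--Cantelli lemma, as $R$ is dyadic.
\end{proof}

A particle in $B_R$ has speed at most $m_R$. Hence, for any motion,
\begin{align}
\int_{-T}^Tm_R\,dt<\frac R2\ \Longrightarrow\ \text{no path meets both $B_{R/2}$ and $B_R^c$ during $[-T,T]$.}\label{conf}
\end{align}
In the setting of Lemma \ref{lem-st}, the hypothesis of \eqref{conf} fails with probability at most $C_TR^{-1/2}$.

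\subsection{Tightness}

Write $\Gamma_k=\Gamma_{L_k}$. Fix $r$ and $T$, and for $R\geq2r$ put
\[
D_R(\Gamma)=\max_{|x_i(0)|<r}\ \sup_{|t|\leq T}\Big|v_i(t)-v_i(0)-\int_0^tF_i^R\,ds\Big|.
\]
Let $L_k\geq200R$. Outside an event of probability $C_TR^{-1/2}$, the paths of $\Gamma_k$ starting in $B_r$ remain in $B_R$, and $\int_{-T}^T\sup_{B_R}|\cE_R|\,dt\leq R^{-1/2}$. The latter follows from \eqref{far} and invariance. By \eqref{split}, we then have $D_R(\Gamma_k)\leq R^{-1/2}$. In particular
\begin{align}
\PP\big(D_R(\Gamma_k)>R^{-1/2}\big)\leq C_TR^{-1/2}.\label{defect}
\end{align}

For $0<\epsilon\leq1$ let $S_\epsilon=0$ if the charges are smeared, and
\[
S_\epsilon=\sum_{i\neq j,\ |x_i|<R}|x_i-x_j|^{1-d}\,\mathbf 1_{\{|x_i-x_j|<\epsilon\}}
\]
if they are points. By \eqref{pair}, $\E_LS_\epsilon\leq CR^d\epsilon$. Also $|F_i^R|\leq CS_\epsilon+C_{R,\epsilon}\,n(B_{4R})$ when $|x_i|<R$. Off the exceptional event, the paths starting in $B_r$ thus satisfy, for $t,t'\in[-T,T]$,
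\[
|v_i(t)-v_i(t')|\leq2R^{-1/2}+C\int_{-T}^TS_\epsilon\,ds+C_{R,\epsilon}|t-t'|^{1/2}\lVert n(B_{4R})\rVert_{L_t^2(-T,T)}.
\]
By invariance, the integral has expectation at most $CTR^d\epsilon$, and the last norm has expectation bounded uniformly in $k$. Choose $R$ large, then $\epsilon$ small, then $|t-t'|$ small. This shows that these velocities are equicontinuous in probability as $k\to\infty$.

The number of the paths and their initial velocities are tight by \eqref{local}. The Arzel\`a--Ascoli theorem and the criterion of Section 2.1 now show that $(\Gamma_k)$ is tight in $\mathbb{M}$.

\subsection{Identification of the limit}

Pass to a subsequence which converges in law. By Skorokhod's theorem we may assume that $\Gamma_k\to\Gamma$ almost surely. Then $\Gamma(0)$ has law $\mu$. Since $\mu$ is translation invariant with finite intensity, almost surely no particle starts on a given sphere.

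Let $\mathcal O_R\subset\mathbb{M}$ be the set of families containing a path with $|x(0)|>R$ which enters $B_{R/2}$ during $[-T,T]$. By \eqref{conf}, $\PP(\Gamma_k\in\mathcal O_R)\leq C_TR^{-1/2}$ for large $k$. The set $\mathcal O_R$ is open, so the same bound holds for $\Gamma$. By the Borel--Cantelli lemma, $\Gamma$ is almost surely a motion.

Off $\mathcal O_R$, the only paths that visit $B_{R/2}$ during $[-T,T]$ are among the finitely many that start in $B_R$, and these converge in $C^1$. Since $R$ is arbitrary, we conclude that
\begin{align}
\Gamma_k(t)\to\Gamma(t)\quad\text{in probability, for every }t.\label{marg}
\end{align}
Hence $\Gamma(t)$ has law $\mu$ for all $t$, and $\Gamma$ is tempered by Lemma \ref{lem-st}.

For point charges, \eqref{pair} applied to $\mu$ shows that $\int_{-T}^TS_1\,dt<\infty$ almost surely, for all $R$ and $T$. A collision at time $t_0$ would give $|x_i(t)-x_j(t)|\leq C|t-t_0|$ near $t_0$, and one of these integrals would diverge because $d\geq2$. So $\Gamma$ has no collisions.

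The force $F_i^R$ has finite range and is continuous away from collisions. The argument that gave \eqref{marg} therefore also gives $D_R(\Gamma_k)\to D_R(\Gamma)$ in probability. Thus \eqref{defect} holds for $\Gamma$, and $D_R(\Gamma)\to0$ almost surely as $R\to\infty$. As $r$ and $T$ are arbitrary, this is \eqref{newton}. Theorem \ref{thm1} is proved.

\section{Proof of Theorem \ref{thm2}: stability based approach}

Throughout this section the charges are smeared, or $d\geq4$. The main step is deterministic.

\begin{proposition}\label{prop-unique}
Two tempered solutions with the same initial configuration coincide.
\end{proposition}

\begin{proof}
Label the solutions $\Gamma=(x_i)$ and $\Gamma'=(x_i')$ so that their initial data agree particle by particle. Fix $T$, and let $C_T$ denote constants depending only on $T$ and on the bounds \eqref{tempered} for the two solutions. It suffices to find $\tau>0$, depending only on these quantities, with the following property: if the solutions agree at $t_0\in[-T,T)$, then they agree on $I=[t_0,t_0+\tau]\cap[-T,T]$. Negative times are handled by time reversal.

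Let $R$ be so large that the hypothesis of \eqref{conf} holds for both solutions at all scales $r\geq R$. Put
\[
\Lambda=\log R,\qquad M(t)=m_{2R^2}(\Gamma(t))+m_{2R^2}(\Gamma'(t)),
\]
so that $\lVert M\rVert_{L^4(-T,T)}\leq C_T\Lambda$. Define $J_r=\{i:|x_i(t_0)|<r\}$ and
\[
y_r(t)=\max_{i\in J_r}\big(\Lambda|x_i(t)-x_i'(t)|+|v_i(t)-v_i'(t)|\big).
\]

Suppose that $R\leq r\leq R^2/16$ and $i\in J_r$. By \eqref{conf}, both $x_i$ and $x_i'$ remain in $B_{2r}$. The function $W_{2\sigma}-W_\sigma$ is smooth and even, so $|F_i^{2\sigma}-F_i^\sigma|\leq b_\sigma$ for dyadic $\sigma\geq2r$. Summing over $\sigma$ and using \eqref{newton} and \eqref{tempered}, we obtain
\begin{align}
\Big|v_i(t)-v_i(t_0)-\int_{t_0}^tF_i^{2r}(\Gamma(s))\,ds\Big|\leq C_Tr^{-1/2},\label{trunc}
\end{align}
and likewise for $\Gamma'$.

A particle $j$ contributes to $F_i^{2r}$ only while it is in $B_{8r}$. If this happens in either solution, then $j\in J_{16r}$ by \eqref{conf}. For $j\in J_{16r}$, both $x_j$ and $x_j'$ remain in $B_{32r}\subset B_{2R^2}$. Lemma \ref{lem-det} now gives
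\begin{align*}
|F_i^{2r}(\Gamma)-F_i^{2r}(\Gamma')|&\leq C\sum_{j\in J_{16r},\ j\neq i}\big(k(x_i-x_j)+k(x_i'-x_j')\big)\frac{y_{16r}}{\Lambda}\\
&\leq C(M^2+M\Lambda)\frac{y_{16r}}{\Lambda}.
\end{align*}
Combining this with \eqref{trunc} and with $\dot x_i-\dot x_i'=v_i-v_i'$, we arrive at
\begin{align}
y_r(t)\leq C_TR^{-1/2}+\int_{t_0}^t\omega(s)\,y_{16r}(s)\,ds,\qquad\omega=C\Big(\Lambda+\frac{M^2}{\Lambda}\Big).\label{boot}
\end{align}

By the Cauchy--Schwarz inequality,
\[
\Omega:=\int_I\omega\,ds\leq C_T(\tau+\tau^{1/2})\Lambda.
\]
Fix $\epsilon=e^{-13}/3$, and choose $\tau$, independently of $R$ and $t_0$, so that $\Omega\leq\epsilon\Lambda$.

Let $K=\lfloor\log_{16}R\rfloor$, and apply \eqref{boot} successively with $r=R,16R,\dots,16^{K-1}R$. For $t\in I$ this yields
\begin{align}
y_R(t)\leq C_TR^{-1/2}e^{\Omega}+\frac{\Omega^{K-1}}{(K-1)!}\int_I\omega\,y_{R^2}\,ds.\label{iter}
\end{align}
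The first term is at most $C_TR^{-1/2+\epsilon}$.

For the second, the particles of $J_{R^2}$ remain in $B_{2R^2}$, so $y_{R^2}\leq4\Lambda R^2+M$. The $L^4$ bound on $M$ then gives $\int_I\omega\,y_{R^2}\,ds\leq C_TR^3$. For large $R$ we have $K-1\geq\Lambda/3$, and hence
\[
\frac{\Omega^{K-1}}{(K-1)!}\leq\Big(\frac{e\epsilon\Lambda}{K-1}\Big)^{K-1}\leq(3e\epsilon)^{\Lambda/3}=R^{-4}.
\]
Thus \eqref{iter} gives $\sup_Iy_R\leq C_TR^{-1/4}$. Every particle belongs to $J_R$ for large $R$, so letting $R\to\infty$ shows that the two solutions agree on $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The tempered solutions form a Borel subset of $\mathbb{M}$, being defined by countably many measurable conditions. On this set the continuous map $\Gamma\mapsto\Gamma(0)$ is injective, by Proposition \ref{prop-unique}. By the Lusin--Souslin theorem \cite[Section 15.A]{Ke}, an injective Borel map between standard Borel spaces has Borel image and Borel inverse. So $\Sigma$ is Borel, and the solution $\Gamma^X$ depends measurably on $X\in\Sigma$.

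Set $\Phi_tX=\Gamma^X(t)$. A time translate of a tempered solution is again a tempered solution. Hence $\Phi_t\Sigma=\Sigma$, and $\Phi_{t+s}=\Phi_t\Phi_s$ by uniqueness.

Let $\Gamma$ be any limit in law of $(\Gamma_{L_k})$. By Theorem \ref{thm1} it is almost surely a tempered solution, so $\Gamma=\Gamma^X$ with $X=\Gamma(0)$ of law $\mu$. This shows that $\mu(\Sigma)=1$. Since $\Gamma(t)=\Phi_tX$ also has law $\mu$, the measure is invariant. All limits of the tight sequence $(\Gamma_{L_k})$ have the same law, so the whole sequence converges, and \eqref{corr} follows from \eqref{marg}.

Finally, suppose that $\Gamma_{L_k}(0)\to X$ in probability. We argue as in \cite{GK}. The pairs $(\Gamma_{L_k},\Gamma^X)$ are tight, and every limit law is carried by pairs of tempered solutions with equal initial data. By Proposition \ref{prop-unique}, it is carried by the diagonal. Therefore $\Gamma_{L_k}\to\Gamma^X$ in probability.
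\end{proof}

We close by noting that \eqref{tempered} need not be assumed for solutions which stay close to equilibrium in law.

\begin{proposition}
Under the hypothesis of Theorem \ref{thm2}, let $\Gamma$ be a random solution of \eqref{newton} such that $\Gamma(t)$ has law at most $A\mu$ for all $t$, for some constant $A$ and some thermodynamic limit $\mu$. Then almost surely $\Gamma(t)=\Phi_t\Gamma(0)$ for all $t$. Moreover, for every $T$, almost surely
\[
\sup_i\ \sup_{|t|\leq T}\frac{|x_i(t)-x_i(0)|}{\log(2+|x_i(0)|)}<\infty.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem-st}, $\Gamma$ is almost surely tempered, which gives the first claim. For large $R$, a path starting in $B_R$ remains in $B_{2R}$ by \eqref{conf}. Its displacement is then at most $\int_{-T}^Tm_{2R}\,dt\leq C_T\log R$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} J. Bourgain, Invariant measures for NLS in infinite volume, Comm. Math. Phys. 210 (2000).

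\bibitem{BB} J. Bourgain and A. Bulut, Invariant Gibbs measure evolution for the radial nonlinear wave equation on the 3d ball, J. Funct. Anal. 266 (2014).

\bibitem{BS} B. Bringmann and G. Staffilani, Invariant Gibbs measures for the one-dimensional quintic nonlinear Schr\"odinger equation in infinite volume, preprint (2025).

\bibitem{CMP} E. Caglioti, C. Marchioro and M. Pulvirenti, Non-equilibrium dynamics of three-dimensional infinite particle systems, Comm. Math. Phys. 215 (2000).

\bibitem{FD} J. Fritz and R. L. Dobrushin, Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction, Comm. Math. Phys. 57 (1977).

\bibitem{FP} J. Fr\"ohlich and Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, Comm. Math. Phys. 59 (1978).

\bibitem{GK} I. Gy\"ongy and N. Krylov, Existence of strong solutions for It\^o's stochastic equations via approximations, Probab. Theory Related Fields 105 (1996).

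\bibitem{I} M. Iacobelli, A new perspective on Wasserstein distances for kinetic problems, Arch. Ration. Mech. Anal. 244 (2022).

\bibitem{K} O. Kallenberg, Random Measures, Theory and Applications, Springer, 2017.

\bibitem{Ke} A. S. Kechris, Classical Descriptive Set Theory, Springer, 1995.

\bibitem{L} O. E. Lanford III, Time evolution of large classical systems, in: Dynamical Systems, Theory and Applications, Lecture Notes in Physics 38, Springer, 1975.

\bibitem{LP} D. Lazarovici and P. Pickl, A mean field limit for the Vlasov--Poisson system, Arch. Ration. Mech. Anal. 225 (2017).

\bibitem{LS} T. Lebl\'e and S. Serfaty, Fluctuations of two dimensional Coulomb gases, Geom. Funct. Anal. 28 (2018).

\bibitem{MPP} C. Marchioro, A. Pellegrinotti and E. Presutti, Existence of time evolution for $\nu$-dimensional statistical mechanics, Comm. Math. Phys. 40 (1975).

\bibitem{MP} C. Marchioro and M. Pulvirenti, Time evolution of infinite one-dimensional Coulomb systems, J. Stat. Phys. 27 (1982).

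\bibitem{M} Ph. A. Martin, Sum rules in charged fluids, Rev. Mod. Phys. 60 (1988).

\bibitem{O} H. Osada, Infinite-dimensional stochastic differential equations related to random matrices, Probab. Theory Related Fields 153 (2012).

\bibitem{OO} H. Osada and S. Osada, Infinite-dimensional stochastic differential equations for Coulomb random point fields, preprint (2025).

\bibitem{PPT} E. Presutti, M. Pulvirenti and B. Tirozzi, Time evolution of infinite classical systems with singular, long range, two body interactions, Comm. Math. Phys. 47 (1976).

\bibitem{T} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, Comm. Pure Appl. Math. 77 (2024).

\end{thebibliography}

\end{document}
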